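\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{defi}[lemm]{Definition}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\ra{\rightarrow}
\def\lra{\longrightarrow}
\def\cO{\mathcal{O}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\fm{\mathfrak{m}}

\begin{document}

\title{Irrational quadric sections of classical Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general quadric section of the ordinary, symplectic
or orthogonal Grassmannian of $k$-planes in $\CC^n$ is not retract rational,
hence not stably rational, when $n\ge 40$ and $3\le k\le n/2-1$. The same
holds for the double covering branched over this section, and the result
extends to most classical flag varieties.
\end{abstract}

\maketitle

\section{Introduction}

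A hyperplane section of a Grassmannian is rational, because in a standard
chart its equation has degree at most one in each coordinate. So the
rationality problem for hypersurfaces in Grassmannians begins in degree two.
The first examples are the quadric sections of $G(2,4)$ and $G(2,5)$, which
are classically known to be rational. One would like to know whether this is
typical, as it is for quadrics in projective space, or an accident of small
dimension.

In projective space a great deal is now known. The specialization method of
Voisin and Colliot-Th\'el\`ene--Pirutka \cite{voisin,ctp} led Schreieder to
a logarithmic bound on the degree \cite{sch}. Recently Hotchkiss \cite{hot}
proved that very general hypersurfaces of degree at least five are stably
irrational in every positive dimension, and B\"ohning, Graf von Bothmer,
Pirutka and Zhang \cite{bbpz} did the same for quartics. Such results can be
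transported to other ambient varieties by the motivic method of Nicaise,
Shinder and Ottem \cite{ns,no}, and Yoshino did so for Grassmannians of lines
\cite{yos}. But a comparison with hypersurfaces of the same degree in
projective space gives no information on quadric sections.

In this paper we settle the question for most Grassmannians of classical
type. Let $\Sigma$ be the variety of $k$-dimensional subspaces of $\CC^n$,
either arbitrary or isotropic for a non-degenerate symmetric or
skew-symmetric form. We show that {\it if $n\ge 40$ and $3\le k\le n/2-1$,
then neither a very general quadric section of $\Sigma$, nor the double
covering of $\Sigma$ branched over it, is retract rational}
(Theorem \ref{main}). In particular these Fano manifolds are not stably
rational. The theorem also covers hypersurfaces of higher degree, and the
flag varieties with a step of dimension $k$ such that $3\le k\le (n-3)/2$.

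The proof needs neither unramified cohomology nor a resolution of the special
fiber. We let the hypersurface acquire double points along a non-uniruled
subvariety $V$, in such a way that the transverse quadratic form has no
non-trivial zero over $\CC(V)$. Then no rational curve defined over this
field can pass through the generic point of $V$, and this obstructs retract
rationality (Theorem \ref{crit}). The use of $R$-equivalence in a
specialization argument is explained in \cite{ctp,ct}. Anisotropic forms
with monomial coefficients are central in \cite{sch}, and irrational strata
of a degeneration provide the obstructions in \cite{ns,no}. What we use
about Grassmannians is that the tautological bundle $\cU$ sits in a trivial
bundle, while $\cU(1)$ is generated by global sections. The second property
produces $V$, and the first one produces quadrics singular along $V$.

We have not tried to optimize the bound on $n$. Our argument does not reach
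the Grassmannians of lines, nor those with $n-2k\le 1$, which include the
Lagrangian Grassmannians and the spinor varieties. It would also be
interesting to decide whether our varieties admit a decomposition of the
diagonal.

\section{Anisotropic singularities}

\subsection{Definition and first properties}

Varieties are complex unless another field is specified. Recall that a
quadratic form over a field is {\it anisotropic} if it has no non-trivial
zero over that field.

\begin{defi}
Let $f$ be a section of a line bundle on a smooth variety $M$. Let
$V\subsetneq M$ be an irreducible closed subvariety, with generic point
$\eta$, and let $\fm$ be the maximal ideal of $\cO_{M,\eta}$. We say that
$f$ is anisotropic along $V$ if, in a local trivialization, $f$ belongs to
$\fm^2$ and its class in $\fm^2/\fm^3=Sym^2(\fm/\fm^2)$ is an anisotropic
quadratic form over $\CC(V)$.
\end{defi}

If $X$ is a proper scheme over a field $F$, then {\it $R$-equivalence} on
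$X(F)$ is the equivalence relation generated by the pairs
$(\gamma(0),\gamma(\infty))$, for $F$-morphisms $\gamma:\PP^1_F\ra X$.

\begin{lemm}\label{isol}
Suppose that $f$ is anisotropic along $V$, that $X_0=\{f=0\}$ is projective,
and that $V$ is not uniruled. Let $K=\CC(V)$, and let $v\in X_0(K)$ be the
generic point of $V$. Then the $R$-equivalence class of $v$ in $X_0(K)$ is
$\{v\}$.
\end{lemm}

\proof Let $\gamma:\PP^1_K\ra X_{0,K}$ satisfy $\gamma(0)=v$. It induces a
local homomorphism $\gamma^*:\cO_{M,\eta}\ra K[[\tau]]$ which is the
identity on the residue fields. Choose a regular system of parameters
$u=(u_1,\ldots,u_\rho)$ of $\cO_{M,\eta}$, and write $f=\sum a_{ij}u_iu_j$.

If $\gamma^*u\ne 0$, then $\gamma^*u=\tau^mw$ for some $m$ and some
$w\in K[[\tau]]^\rho$ with $w(0)\ne 0$. The coefficient of $\tau^{2m}$ in the
identity $\gamma^*f=0$ is
$$\sum a_{ij}(v)w_i(0)w_j(0)=0,$$
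which contradicts the anisotropy. So $\gamma^*u=0$, and $\gamma$ takes its
values in $V_K$. We can then see $\gamma$ as a rational map from
$V\times\PP^1$ to $V$, restricting to the identity on $V\times\{0\}$.
Since $V$ is not uniruled, $\gamma$ must be constant. \qed

\medskip
We need two known facts about $R$-equivalence. The first one is proved in
\cite[Theorem 2.3.6]{am}, see also \cite[\S 8]{ks}.

\begin{lemm}\label{retract}
Let $X$ be a smooth projective retract rational variety over a field $F$ of
characteristic zero. For any extension $F'$ of $F$, any two points of $X(F')$
are $R$-equivalent.
\end{lemm}

The second one is the specialization of $R$-equivalence, due to Koll\'ar and
Madore (see \cite{kol,ct}). We recall the argument.

\begin{lemm}\label{spec}
Let $\cX$ be a projective scheme over $F[[t]]$. Two $R$-equivalent points of
$\cX(F((t)))$ specialize to $R$-equivalent $F$-points of the special fiber.
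\end{lemm}

\proof A morphism from $\PP^1_{F((t))}$ to the generic fiber extends to a
morphism $S\ra\cX$, where $S$ is obtained from $\PP^1_{F[[t]]}$ by
successively blowing up closed points. It is enough to see that all the
$F$-points of the special fiber of $S$ are $R$-equivalent. This is true for
$\PP^1_F$, and is preserved by each blow-up. Indeed non-constant morphisms
from $\PP^1_F$ lift to the blow-up, and two distinct $F$-points with the same
image lie on an exceptional curve isomorphic to $\PP^1_F$. \qed

\subsection{A criterion for irrationality}

Let $Y$ be a smooth projective variety, and $H$ an ample and globally
generated line bundle. Let $A$ be a vector space, and
$W\subset A\otimes\cO_Y$ a subbundle of rank $\rho\ge 1$ such that
$E=W\otimes H$ is globally generated. A quadratic form $q$ on $A$ restricts
to a quadratic form $q_W$ on $W$, and sends any section $s$ of $E$ to a
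section $q(s)$ of $H^2$. We say that $s$ is {\it transverse} if its
differential is surjective at each of its zeros.

\begin{theo}\label{crit}
Let $V$ be a positive dimensional component of the zero locus of a transverse
section $s$ of $E$. Suppose that
\begin{enumerate}
\item $V$ is not uniruled,
\item the form $q_W(w)-z^2$, in $\rho+1$ variables, is anisotropic over
$\CC(V)$.
\end{enumerate}
Then for any globally generated line bundle $N$, a very general member of
$|H^2\otimes N|$ is not retract rational. The double covering of $Y$ defined
by a very general section of $H^2$ is not retract rational either.
\end{theo}

\proof Let $\eta$ be the generic point of $V$, and $K=\CC(V)$. Choose
sections $s'$ of $E$ and $h$ of $N$ which do not vanish at $\eta$. In the
case of the double covering we take $N=\cO_Y$ and $h=1$. Let
$$f=h\,q(s),\qquad g=h\,q(s').$$
Near $\eta$ we trivialize $H$ and $W$, and we trivialize $N$ by $h$. The
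coordinates $u_1,\ldots,u_\rho$ of $s$ form a regular system of parameters of
$\cO_{Y,\eta}$, and $f=q_W(u)$. By (2), $f$ is anisotropic along $V$ in $Y$.
Likewise $f-z^2$ is anisotropic along $V$ in the total space of $H$, where
$z$ is the tautological section and $V$ is placed in the zero section.

\smallskip\noindent {\it The degeneration}.
Choose a countable algebraically closed field $k_0\subset\CC$ over which $Y$,
$H$ and $N$ are defined, and a basis of $B=H^0(Y,H^2\otimes N)$ defined over
$k_0$. There exists $f_t\in B\otimes\CC[[t]]$, with coordinates algebraically
independent over $k_0$, such that
$$f_t\equiv f-t^2g \pmod{t^3}.$$
Let $\cX$ be the hypersurface $f_t=0$, or the double covering $z^2=f_t$,
according to the case. It is flat and projective over $\CC[[t]]$. Its generic
fiber is smooth and geometrically connected, by Bertini's theorem. Denote the
special fiber by $X_0$.

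The coordinates of a very general element of $B$ are also algebraically
independent over $k_0$. The field $\Omega=\bigcup_e\CC((t^{1/e}))$ is
algebraically closed and has the cardinality of $\CC$. So there is a
$k_0$-isomorphism $\CC\simeq\Omega$ which carries these coordinates to those
of $f_t$. It is therefore enough to prove that $\cX_\Omega$ is not retract
rational.

\smallskip\noindent {\it Lifting the generic point of $V$}.
Identify the completion of $\cO_{Y,\eta}$ with $K[[u_1,\ldots,u_\rho]]$, as a
$\CC$-algebra. Let $w\in K^\rho$ be the value of $s'$ at $\eta$. The value of
$g$ is then $c=q_W(w)$, which is non-zero by (2). Substituting
$u=t\lambda w$, we get
$$f_t=t^2\big(c(\lambda^2-1)+t\,r(\lambda,t)\big),\qquad
r\in K[\lambda][[t]].$$
By Hensel's lemma this vanishes for some $\lambda\in 1+tK[[t]]$. Setting
$z=0$ in the case of the double covering, we obtain a $K[[t]]$-point of $\cX$
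which specializes to the generic point $v\in X_0(K)$ of $V$.

\smallskip\noindent {\it Conclusion}.
Suppose that $\cX_\Omega$ is retract rational. Then for some $e$ the generic
fiber of $\cX$ is retract rational over $\CC((t^{1/e}))$, and has a point
over this field. This point specializes to some $x\in X_0(\CC)$. By Lemma
\ref{retract} our two points are $R$-equivalent over $K((t^{1/e}))$. By Lemma
\ref{spec}, $v$ and $x$ are $R$-equivalent in $X_0(K)$. They are distinct
since $\dim V>0$, and this contradicts Lemma \ref{isol}. \qed

\section{Quadratic forms with polynomial coefficients}

\subsection{Reduction to a tangent space}

We will check condition (2) of Theorem \ref{crit} at a single point of $V$.
Consider a vector space $T$, and a quadratic form $Q$ in $\rho\ge 1$
variables whose coefficients are homogeneous polynomials on $T$, of the same
degree $d\ge 1$. We say that $Q$ is {\it good} on a subspace $T'\subset T$ if
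the form $Q_{|T'}(w)-z^2$ is anisotropic over $\CC(T')$. This forces
$T'\ne 0$.

\begin{lemm}\label{good}
\begin{enumerate}
\item If $Q$ is good on $T'$, it is good on any subspace containing $T'$.
\item In any Grassmannian of subspaces of $T$, those on which $Q$ is not good
form a countable union of closed subsets.
\item Let $y$ be a smooth point of a variety $V$. Let $\tilde Q$ be a
quadratic form with coefficients in $\fm_y^d\subset\cO_{V,y}$, and $Q$ its
class modulo $\fm_y^{d+1}$. If $Q$ is good on $T_yV$, then
$\tilde Q(w)-z^2$ is anisotropic over $\CC(V)$.
\end{enumerate}
\end{lemm}

\proof For (1) we may suppose that $T'$ is a hyperplane $\{x=0\}$ of the
larger subspace. A non-trivial solution of $Q(w)=z^2$ on the latter can be
chosen polynomial and not divisible by $x$. It then restricts to a
non-trivial solution on $T'$.

For (2), consider the pairs made of a subspace and a non-zero polynomial
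solution on it, of degree at most $m$ and up to scalar. They form a closed
subset of a projective bundle over the Grassmannian. Its image is closed, and
we take the union over $m$.

For (3), a non-trivial solution of $\tilde Q(w)=z^2$ can be chosen with
entries in $\cO_{V,y}$, and then $w\ne 0$. Let $w_m$ be the initial term of
$w$, of degree $m$. Since $Q$ is good, $Q(w_m)\ne 0$. So $Q(w_m)$ is the
initial term of $\tilde Q(w)$, hence the square of the initial term of $z$.
This is a contradiction. \qed

\subsection{Two sources of good forms}

The first one is classical.

\begin{lemm}\label{mono}
A diagonal form is good if its coefficients are distinct square-free
monomials of degree $d\ge 1$.
\end{lemm}

\proof Fix a monomial order. In a polynomial identity
$\sum\mu_iw_i^2-z^2=0$, where the $\mu_i$ are the given monomials, the leading
monomials of the non-zero terms have exponents which are pairwise distinct
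modulo two. They cannot cancel. \qed

\medskip
The second one is essentially a special case of the version of the
Amer--Brumer theorem given by Colliot-Th\'el\`ene and Levine \cite{ctl}.

\begin{lemm}\label{free}
Let $\beta:\CC^\rho\ra T^\vee$ be a homogeneous quadratic map such that
$\beta(w)\ne 0$ for all $w\ne 0$. Then the form
$Q(w)=\langle\beta(w),\varphi\rangle$, whose coefficients are linear in
$\varphi\in T$, is good on $T$.
\end{lemm}

\proof We first show that $Q$ is anisotropic. This is clear if $\rho=1$, so
let $\rho\ge 2$. The hypersurface $D\subset\PP(T)\times\PP^{\rho-1}$ defined
by $Q$ is a projective bundle over $\PP^{\rho-1}$. Its Chow ring is therefore
generated by the hyperplane classes $h_1,h_2$ of the two factors. The class
$h_1^ih_2^{\rho-2-i}$ has degree two over $\PP(T)$ if $i=0$, and degree zero
otherwise. So $D\ra\PP(T)$ has no rational section. As $\CC(T)$ is purely
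transcendental over $\CC(\PP(T))$, the form $Q$ is anisotropic over $\CC(T)$.

Now if $w$ is a non-zero polynomial vector of degree $m$, it follows that
$Q(w)$ has degree exactly $2m+1$. So it is not a square. \qed

\section{Classical Grassmannians}

\subsection{Local description}

Let $3\le k\le n/2-1$, and let $\Sigma$ be one of the following varieties:
$$\begin{array}{lcccc}
\Sigma & \dim\Sigma & \iota & R & \epsilon\\
G(k,n) & k(n-k) & n & 0 & 1\\
IG(k,n) & k(n-k)-k(k-1)/2 & n-k+1 & \wedge^2U & 1\\
OG(k,n) & k(n-k)-k(k+1)/2 & n-k-1 & Sym^2U & 0
\end{array}$$

\medskip\noindent
Here $IG(k,n)$ and $OG(k,n)$ are the symplectic and orthogonal Grassmannians.
We denote by $\cU$ the tautological bundle and by $\cO(1)=\det\cU^\vee$ the
Pl\"ucker line bundle. The integer $\iota$ is defined by
$K_\Sigma=\cO(-\iota)$. The last two columns are used below.

Fix a point $y=[U]$ of $\Sigma$, and a decomposition $\CC^n=U\oplus U'$. Let
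$U^\perp\subset(\CC^n)^\vee$ be the annihilator of $U$, which is the dual of
$U'$. A point near $y$ is the graph of some $\varphi\in Hom(U,U')$, and we
trivialize $\cU$ by $w\mapsto w+\varphi(w)$. The tangent space $T_y\Sigma$ is
a subspace of $Hom(U,U')$, and
$$T_y^\vee\Sigma=(U\otimes U^\perp)/R,$$
with $R$ as in the table. In the isotropic cases we use the bilinear form to
embed $U$ in $U^\perp$. In these cases we let $U''\subset U'$ be the space of
vectors orthogonal to $U$, which has dimension $n-2k$. For $G(k,n)$ we let
$U''$ be any subspace of $U'$ of this dimension. We always have
$$Hom(U,U'')\subset T_y\Sigma.$$

The bundle $\cU(1)=\wedge^{k-1}\cU^\vee$ is generated by the skew-symmetric
$(k-1)$-forms on $\CC^n$. For $\theta\in\wedge^{k-2}U^\vee$ and
$\psi\in U^\perp$, the form $\theta\wedge\psi$ restricts to the graph of
$\varphi$ as $\theta\wedge\varphi^*\psi$. Identifying $\wedge^{k-2}U^\vee$
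with $\wedge^2U$, we get for each $\alpha\in\wedge^2U\otimes U^\perp$ a global
section $s_\alpha$ of $\cU(1)$, given in our trivialization by
$$\langle s_\alpha(\varphi),\xi\rangle=
\langle i_\xi\alpha,\varphi\rangle,\qquad \xi\in U^\vee.$$
Here $i_\xi\alpha\in U\otimes U^\perp$ denotes the contraction.

Now fix an integer $a\ge 1$, and let
$$A=(\CC^n)^{\oplus a},\qquad W=\cU^{\oplus a},\qquad \rho=ak.$$
An $a$-tuple $\alpha=(\alpha_1,\ldots,\alpha_a)$ defines a section $s_\alpha$
of $W(1)$ vanishing at $y$. The transpose of its differential at $y$ is the
map
$$\nu_\alpha:(U^\vee)^{\oplus a}\lra T_y^\vee\Sigma,\qquad
\nu_\alpha(\xi)=\sum_{j=1}^a i_{\xi_j}\alpha_j.$$
We denote by $T_\alpha\subset T_y\Sigma$ the kernel of the differential,
which is the annihilator of the image of $\nu_\alpha$.

\begin{defi}
A quadratic form $q$ on $A$ and an $a$-tuple $\alpha$ form an admissible pair
if
\begin{enumerate}
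\item $\nu_\alpha$ is injective,
\item in our trivialization $q_W$ is given by a form $Q$ whose coefficients
are homogeneous polynomials in $\varphi$, of the same positive degree, and
$Q$ is good on $T_\alpha$.
\end{enumerate}
\end{defi}

We give two constructions of admissible pairs, one for small $k$ and one for
large $k$.

\subsection{A monomial construction}

\begin{prop}\label{narrow}
Suppose that there is an integer $m\ge 5$ such that $km\le n-2k$ and
$a\le 2m$. Then an admissible pair exists.
\end{prop}

\proof Choose a basis $e_i$ of $U$, indexed by the integers modulo $k$.
Choose independent vectors $g_{i,p}\in U''$, for $1\le p\le m$. Complete them
to a basis of $U'$, and let $\psi_{i,p}\in U^\perp$ be the corresponding
coordinates. Let $T'\subset T_y\Sigma$ be the space of maps of the form
$$\varphi(e_i)=\sum_{p=1}^m t_{i,p}\,g_{i,p}.$$

Since $a\le 2m\le\binom m2$, we can choose $a$ distinct two-element subsets
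$\{p_j,p'_j\}$ of $\{1,\ldots,m\}$. Define
$$q(x_1,\ldots,x_a)=\sum_{i,j}\psi_{i,p_j}(x_j)\,\psi_{i,p'_j}(x_j).$$
As the $\psi_{i,p}$ vanish on $U$, the coefficients of $Q$ are quadratic
forms in $\varphi$. Writing $w_j=\sum_iw_{j,i}e_i$, we get
$$Q_{|T'}(w)=\sum_{i,j}t_{i,p_j}t_{i,p'_j}\,w_{j,i}^2.$$
By Lemma \ref{mono}, $Q$ is good on $T'$.

Now choose general scalars $c_{i,p,j}$, and let
$$\alpha_j=\sum_{i,p}c_{i,p,j}\,(e_{i+1}\wedge e_{i+2})\otimes\psi_{i,p}.$$
Since $k\ge 3$, the indices $i+1$ and $i+2$ differ from $i$. So
$\psi_{i,p}$ vanishes on $\varphi(e_{i+1})$ and $\varphi(e_{i+2})$ for all
$\varphi\in T'$. This shows that $T'\subset T_\alpha$, and $Q$ is good on
$T_\alpha$ by Lemma \ref{good} (1).

Finally, suppose that $\nu_\alpha(\xi)=0$. Evaluating on the tangent vectors
$e_{i+2}^\vee\otimes g_{i,p}$ and $e_{i+1}^\vee\otimes g_{i,p}$, we get
$$\sum_jc_{i,p,j}\,\xi_j(e_{i+1})=\sum_jc_{i,p,j}\,\xi_j(e_{i+2})=0$$
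for all $i$ and $p$. For a given $l$, take $i=l-1$ and $i=l-2$. We see that
the vector $(\xi_j(e_l))_j\in\CC^a$ is killed by $2m\ge a$ general linear
forms. Hence $\xi=0$. \qed

\subsection{A general position construction}

\begin{prop}\label{wide}
Suppose that
$$a\le n-2k+\epsilon\qquad\mbox{and}\qquad 2ak\le\dim\Sigma-(n-k).$$
Then an admissible pair exists.
\end{prop}

\proof Let $b=(b_1,\ldots,b_a):U^{\oplus a}\ra(U^\perp)^{\oplus a}$ be a
linear map. Let $p:A\ra U^{\oplus a}$ be the projection along
$U'^{\oplus a}$, and define
$$q(x)=\sum_j\langle b_j(p(x)),x_j\rangle.$$
Then $Q(w)=\langle\beta(w),\varphi\rangle$, where
$$\beta(w)=\sum_jw_j\otimes b_j(w)\in U\otimes U^\perp.$$
We keep the notation $\beta(w)$ for the image in $T_y^\vee\Sigma$. We will
choose $b$ and $\alpha$ so that
\begin{equation}\label{avoid}
\beta(w)\ne\nu_\alpha(\xi)\qquad\mbox{for all }(w,\xi)\ne(0,0).
\end{equation}
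For $w=0$ this says that $\nu_\alpha$ is injective. For $w\ne 0$ it says that
$\beta(w)$ restricts to a non-zero linear form on $T_\alpha$, so that $Q$ is
good on $T_\alpha$ by Lemma \ref{free}.

\smallskip\noindent {\it First case: $\xi=0$}.
Let $w\ne 0$, and let $S\subset U$ be the span of the $w_j$, of dimension
$r\ge 1$. As $b$ varies, $b(w)$ takes all values. So the linear map
$b\mapsto\beta(w)$ has the same image in $T_y^\vee\Sigma$ as
$S\otimes U^\perp$. The intersection of $S\otimes U^\perp$ with $R$ is $0$,
$\wedge^2S$ or $Sym^2S$, according to the case. Hence the rank of this linear
map is at least
$$r\Big(n-k+\epsilon-\frac{r+1}{2}\Big)\ge r(a+k-r),$$
by our first hypothesis. The tuples $w$ of rank $r$, up to scalar, form a
variety of dimension $r(a+k-r)-1$. Therefore, for a general $b$, we have
$\beta(w)\ne 0$ for all $w\ne 0$. We fix such a $b$.

\smallskip\noindent {\it Second case: $\xi\ne 0$}.
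Let $P=(\wedge^2U\otimes U^\perp)^{\oplus a}$. Let $I$ be the set of triples
$(w,\xi,\alpha)$ with $\xi\ne 0$, $\alpha\in P$ and
$\beta(w)=\nu_\alpha(\xi)$. If $\xi_j\ne 0$, the contraction by $\xi_j$ maps
$\wedge^2U\otimes U^\perp$ onto $\ker\xi_j\otimes U^\perp$, which has
codimension $n-k$ in $U\otimes U^\perp$. So the linear map
$\alpha\mapsto\nu_\alpha(\xi)$ has rank at least
$\dim\Sigma-(n-k)\ge 2\rho$. As the pairs $(w,\xi)$ depend on $2\rho$
parameters, we get $\dim I\le\dim P$.

On the other hand $I$ is stable under
$(w,\xi,\alpha)\mapsto(\lambda w,\lambda^2\xi,\alpha)$, for
$\lambda\in\CC^*$. So every non-empty fiber of the projection $I\ra P$ has
positive dimension. This projection is therefore not dominant, and a general
$\alpha$ satisfies (\ref{avoid}). \qed

\medskip
Together, the two constructions cover the range we need.

\begin{lemm}\label{numbers}
Suppose that $n\ge 40$. Let $\kappa=n$ if $n-2k\ge 3$, and $\kappa=\iota$ if
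$n-2k=2$. Then $a=\lceil\kappa/(k-1)\rceil$ satisfies the hypothesis of
Proposition \ref{narrow} if $k\le 4$, and that of Proposition \ref{wide} if
$k\ge 5$.
\end{lemm}

\proof These elementary inequalities are checked in the Appendix. \qed

\subsection{Quadric sections and double coverings}

By a {\it flag variety over $\Sigma$} we mean a projective homogeneous
variety $Y$ under the corresponding group $SL_n$, $Sp_n$ or $Spin_n$, with an
equivariant projection $\pi:Y\ra\Sigma$.

\begin{theo}\label{main}
Let $n\ge 40$ and $3\le k\le n/2-1$, and let $\Sigma$ be $G(k,n)$, $IG(k,n)$
or $OG(k,n)$. Let $Y$ be $\Sigma$ itself or, if $n-2k\ge 3$, any flag variety
over $\Sigma$. Let $H$ be an ample line bundle and $N$ a nef line bundle on
$Y$. Then the following varieties are not retract rational:
\begin{enumerate}
\item a very general member of $|H^2\otimes N|$,
\item the double covering of $Y$ branched over a very general member of
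$|H^2|$.
\end{enumerate}
In particular, a very general section of $\Sigma$ by a hypersurface of any
degree at least two is not stably rational.
\end{theo}

\proof We check the hypotheses of Theorem \ref{crit}. Nef line bundles on $Y$
are globally generated. The line bundle $H\otimes\pi^*\cO(-1)$ is nef,
because $\pi^*\cO(1)$ has degree zero or one on each Schubert curve. Let
$\kappa$ and $a$ be as in Lemma \ref{numbers}. We use the subbundle $\pi^*W$
of $A\otimes\cO_Y$. The homogeneous bundle $E=\pi^*W\otimes H$ is globally
generated, since $W(1)$ is.

\smallskip\noindent {\it The canonical class}.
In additive notation, $K_Y+\kappa H$ is nef. This is clear when $Y=\Sigma$.
In general, the anticanonical degree of the Schubert curve attached to a
simple root $\delta$ is $2-\sum_\gamma\langle\gamma,\delta^\vee\rangle$,
where $\gamma$ runs over the positive roots of the Levi factor. Each
$\langle\gamma,\delta^\vee\rangle$ is non-positive. So this degree is at most
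the index of the generalized Grassmannian attached to $\delta$, which is at
most $n$. It follows that
$$K_Y+\det E=(K_Y+\kappa H)+\big(a(k-1)-\kappa\big)H
+a\big(H-\pi^*\cO(1)\big)$$
is nef. By adjunction, every component of the zero locus of a transverse
section of $E$ has nef canonical class, and so is not uniruled.

\smallskip\noindent {\it The choice of the section}.
By Lemma \ref{numbers} there is an admissible pair $(q,\alpha)$. Choose a
point $\tilde y\in Y$ over $y$, and a section $h$ of
$H\otimes\pi^*\cO(-1)$ not vanishing at $\tilde y$. Let $B_0$ be the space of
sections of $E$ that vanish at $\tilde y$. It contains
$s_0=h\,\pi^*s_\alpha$, whose differential at $\tilde y$ is surjective, with
kernel $(d\pi)^{-1}(T_\alpha)$. We pull $Q$ back to $T_{\tilde y}Y$. The
kernel of $ds_0$ contains a subspace mapping isomorphically to $T_\alpha$, so
$Q$ is good on this kernel by Lemma \ref{good} (1). By Lemma \ref{good} (2),
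for a very general $s\in B_0$ the differential $ds$ at $\tilde y$ is
surjective, and $Q$ is good on its kernel.

Moreover, a general $s\in B_0$ is transverse. Indeed, transverse sections
form a dense open subset of $H^0(Y,E)$, by Bertini's theorem. All sections
close to $s_0$ have a zero, by the implicit function theorem. So some
transverse section has a zero, which we can move to $\tilde y$ by the group
action. Thus the open set of transverse sections meets $B_0$.

\smallskip\noindent {\it Conclusion}.
Take $s\in B_0$ with all these properties, and let $V$ be the component of
its zero locus through $\tilde y$. It is not uniruled. The form $Q$ is good
on $T_{\tilde y}V$, and in particular $\dim V>0$. The coefficients of $q_W$
are homogeneous polynomials of some degree $d$ in the entries of $\varphi$,
and these entries vanish at $\tilde y$. So on $V$ the coefficients belong to
$\fm_{\tilde y}^d$, and their classes modulo $\fm_{\tilde y}^{d+1}$ define
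the restriction of $Q$ to $T_{\tilde y}V$. By Lemma \ref{good} (3), the form
$q_W(w)-z^2$ is anisotropic over $\CC(V)$, and Theorem \ref{crit} applies.
\qed

\medskip\noindent {\it Remark}. The proof of Theorem \ref{crit} shows
slightly more than the statement: each of these varieties has two points that
are not $R$-equivalent over some extension of $\CC$.

\section{Appendix: Proof of Lemma \ref{numbers}}

In all cases $\kappa\le n$, so that $a\le(n+k-2)/(k-1)$.

\medskip\noindent
{\it First case: $k=3$ or $4$}. Let $m=\lfloor(n-2k)/k\rfloor$, which is at
least $8$. Since $n\ge 40$, we have
$$2m\ge\frac{2(n-8)}{3}\ge\frac{n+1}{2}\ge a\qquad\mbox{if }k=3,$$
$$2m\ge\frac{n-11}{2}\ge\frac{n+2}{3}\ge a\qquad\mbox{if }k=4.$$

\medskip\noindent
{\it Second case: $k\ge 5$}. We first check that $a\le e+\epsilon$, where
$e=n-2k$.

Suppose that $e\ge 3$. The inequality $a\le e$ is equivalent to
$n\le e(k-1)$, that is, to $e(k-2)\ge 2k$. This holds for $k\ge 6$ because
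$e\ge 3$, and for $k=5$ because then $e\ge 30$.

Suppose that $e=2$, so that $k\ge 19$. For $G(k,n)$ we have $\kappa=2k+2$ and
$a=3=e+\epsilon$. For $IG(k,n)$ and $OG(k,n)$ we have $\kappa=k+3$ and
$\kappa=k+1$ respectively, and $a=2$.

There remains to check that $2ak\le\dim\Sigma-(n-k)$. Since $k\ge 5$ we have
$2ak\le\frac52(n+k-2)$. So it is enough to prove the positivity of
$$F(k)=(k-1)(n-k)-\frac{k(k+1)}{2}-\frac52(n+k-2)$$
for $5\le k\le n/2$. This is a concave function of $k$, and
$$F(5)=\frac{3n-85}{2},\qquad F(n/2)=\frac{n^2-36n+40}{8}.$$
Both are positive for $n\ge 40$. \qed

\end{document}
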